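\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Afrak}{\mathfrak{A}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
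\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Ws}{\mathrm{W}^*}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\title{Continuous Tensor Categories from Conformal Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the representations of any conformal net form a balanced continuous tensor category, as conjectured by Mar\'in-Salvador. No rationality, strong additivity or type~I hypothesis is needed. We attach to the net a separable $\Cs$-algebra whose representations are exactly those of the net, and whose correspondences are the continuous families of such representations. Fusion, associators, braiding and balance are all defined over this algebra. The analytic input is that states of bounded energy are locally normal uniformly over all sectors. We also prove that the unitary Drinfeld centre of the category of representations is the category of representations of the tensor square of the net. This extends factorizability from completely rational nets to all conformal nets.
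\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background and motivation}
A conformal net $\A$ describes a unitary chiral conformal field theory through the von Neumann algebras $\A(I)$ of observables in the intervals of the circle. Its representations form a braided tensor category $\Rep(\A)$ \cite{DHR,FRS1,GF,Gui}, which is balanced by the rotation through a full turn \cite{GL,MSbal}. For completely rational nets, Kawahigashi, Longo and M\"uger proved that this category is modular \cite{KLM}. That class leaves out some of the most basic examples. The sectors of the Heisenberg net and of the Virasoro nets with $c\geq1$ depend on a real parameter \cite{BMT,Carpi}, and the fusion of two irreducible representations of a net can be a direct integral \cite{MSheis}.

To describe categories of this kind, Mar\'in-Salvador introduced continuous tensor categories \cite{MS}. Such a category consists of all representations of a separable $\Cs$-algebra $B$. Its tensor product is induced by a correspondence between $B$ and $B\otimes B$, and its structure maps by intertwiners of correspondences. The expectation that conformal nets always give examples is a main motivation of \cite{MS}, and it was later made a formal conjecture.

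\begin{conjecture*}[\cite{MS,MSheis}]
For every conformal net $\A$, there is a balanced continuous tensor category whose underlying balanced tensor category is $\Rep(\A)$.
\end{conjecture*}

The conjecture holds for completely rational nets by \cite{KLM}, and for the Heisenberg net by \cite{MSheis}, where the $\Z/2$-orbifold of that net is also described. These cases rest on finiteness or on a classification of the sectors. In this paper we prove the conjecture in general.

\subsection*{The $\Cs$-algebra of a conformal net}
The first obstacle is to find any $\Cs$-algebra with the correct representations. The universal algebra of \cite{FRS2} has too many, since a limit of locally normal states need not be locally normal. For completely rational nets, Carpi, Conti, Hillier and Weiner found a suitable algebra, a finite direct sum of copies of the compact operators \cite{CCHW}. In general one needs a form of local compactness for the space of sectors. We obtain it from the energy. Write $P^\pi_E$ for the spectral projection of the conformal Hamiltonian $L_0$ of a representation $\pi$ for the interval $[0,E]$.

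\begin{theorem*}[Theorem \ref{thm:uniform}]
If a bounded sequence $x_n\in\A(I)$ converges strongly to $0$ in the vacuum representation, then $\sup_\pi\|\pi(x_n)P_E^\pi\|\to0$ for every $E$. The supremum runs over all representations of $\A$.
\end{theorem*}

We first show that a state of bounded energy is within a constant times $|I|^{1/2}$ of the vacuum on an interval $I$. The nonzero Fourier modes of a local operator are controlled by a commutator argument due to Buchholz \cite{Buc}, and we reach the zero mode through M\"obius covariance. An analyticity argument in the tradition of Borchers \cite{Bor} then spreads normality from short intervals to all intervals. A related bound, on the relative entropy of localized states in terms of their energy, is due to Longo \cite{Longo}; we do not use it.

We let $B_\A$ be the $\Cs$-algebra generated by the operators $af(L_0)b$, where $a$ and $b$ are products of local observables and $f$ vanishes at infinity. Algebras of a similar shape were constructed for semibounded representations of Lie groups in \cite{NSZ}. A \emph{family} of representations of $\A$ over a $\Cs$-algebra $D$ is an action of $\A$ on a Hilbert $D$-module which is strongly continuous on bounded sets.

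\begin{theorem*}[Proposition \ref{prop:separable} and Theorem \ref{thm:universal}]
The algebra $B_\A$ is separable, and $B_\A$--$D$-correspondences are the same as families of representations of $\A$ over $D$. In particular, $\Rep(B_\A)=\Rep(\A)$.
\end{theorem*}

This universal property makes the topology canonical. It also shows that the irreducible sectors of conformal weight at most $E$ form a compact, possibly non-Hausdorff, space.

\subsection*{Continuity of fusion}
Our main result is the following.

\begin{theorem*}[Theorem \ref{thm:main}]
For every conformal net $\A$, the algebra $B_\A$ is a balanced continuous tensor category whose underlying balanced $\Ws$-tensor category is $\Rep(\A)$.
\end{theorem*}

The proof carries out the construction of Doplicher, Haag and Roberts \cite{DHR,FRS1} with coefficients in Hilbert modules. With finite-dimensional coefficients, our localized families are the analogues of the amplimorphisms of \cite{SV}. The coherence identities must hold over maximal tensor products, so it is not enough to know them for tensor products of representations. The split property \cite{MTW} allows us to prove them directly.

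\subsection*{The Drinfeld centre}
The category $\Rep(\A)$ need not be rigid, so it cannot be modular in the usual sense. However, a modular category $\mathcal C$ is \emph{factorizable}: its Drinfeld centre is the product of $\mathcal C$ and its reverse \cite{Mug}. This property makes sense without rigidity, and it always holds.

\begin{theorem*}[Theorem \ref{thm:centre}]
For every conformal net $\A$, fusion induces an equivalence of $\Ws$-tensor categories
\[
\Rep(\A\otimes\A)=\Rep(B_\A\otimes B_\A)\xrightarrow{\ \simeq\ }\Zcal(\Rep(\A)),
\]
where the half-braiding uses the braiding on the first copy of $\A$ and its inverse on the second.
\end{theorem*}

In particular the centre is again a continuous tensor category, although no continuity is imposed on half-braidings. For completely rational nets the theorem follows from \cite{KLM,Mug}, by arguments that count dimensions. We keep the idea from \cite{KLM} of studying charge transporters between two intervals. In place of dimension counts we use the double-cover solitons of Longo and Xu \cite{LX}, together with an absorption argument. Absorbing objects were used by Henriques to compute a different centre, that of the solitons of a net of finite index \cite{HenBi}.

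Our results are structural. We do not compute $B_\A$ for new examples, and we do not decide whether it is always of type I.

\section{Preliminaries}

\subsection{Continuous tensor categories}\label{sec:ctc}
We follow \cite[Sec.~3]{MS}. Coefficient $\Cs$-algebras are separable and Hilbert modules are countably generated. Hilbert spaces are separable, apart from the auxiliary spaces in Section \ref{sec:algebra}. We write $\otimes$ for the maximal tensor product of $\Cs$-algebras and for the associated exterior product of Hilbert modules, and $\vt$ for the tensor product of von Neumann algebras.

A \emph{$B$--$D$-correspondence} is a Hilbert $D$-module $X$ with a nondegenerate $*$-homomorphism from $B$ to the algebra $\Lcal(X)$ of adjointable operators. Its \emph{base change} along a $D$--$D'$-correspondence $Y$ is $X\otimes_DY$.

\begin{definition}[\cite{MS,MSheis}]
A \emph{continuous tensor category} consists of a separable $\Cs$-algebra $B$, a $B$--$(B\otimes B)$-correspondence $\Tcal$, a representation $\mathbf 1$ of $B$, a unitary intertwiner
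\[
\Tcal\otimes_{B\otimes B}(\Tcal\otimes B)\longrightarrow\Tcal\otimes_{B\otimes B}(B\otimes\Tcal),
\]
and unitary unitors, subject to the pentagon and triangle identities. A \emph{braiding} is a unitary intertwiner $\beta$ from $\Tcal$ to its base change along the flip of $B\otimes B$, subject to the hexagon identities. A \emph{balance} is a unitary automorphism $\theta$ of the correspondence $B$, trivial on $\mathbf 1$, which satisfies \eqref{eq:balance} below.
\end{definition}

Given correspondences $X$ and $Y$ with a left action of $B$, put $X\boxtimes Y:=\Tcal\otimes_{B\otimes B}(X\otimes Y)$. Every $X$ is the base change $B\otimes_BX$ of $B$. Hence an associator, a braiding and a balance are the same as unitaries
\[
(X\boxtimes Y)\boxtimes Z\to X\boxtimes(Y\boxtimes Z),\qquad\beta_{X,Y}:X\boxtimes Y\to Y\boxtimes X,\qquad\theta_X:X\to X
\]
which are natural and compatible with base change. We suppress the flips of the coefficient algebras. In these terms the axioms take their usual form, and the one for $\theta$ reads
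\begin{equation}\label{eq:balance}
\theta_{X\boxtimes Y}=\beta_{Y,X}\,\beta_{X,Y}\,(\theta_X\boxtimes\theta_Y).
\end{equation}
Restricting to Hilbert spaces gives the \emph{underlying} balanced $\Ws$-tensor category $\Rep(B)$.

\subsection{Conformal nets and their representations}
An \emph{interval} is a nonempty, nondense, connected open subset $I\subset S^1$. We write $|I|$ for its length, $I'$ for the interior of its complement, and $I\Subset J$ if $\overline I\subset J$. Intervals are oriented anticlockwise, and $R_t$ is the anticlockwise rotation by $t$.

A \emph{conformal net} is an inclusion-preserving assignment of von Neumann algebras $\A(I)$ on a Hilbert space $H_0$ to intervals, such that the algebras of disjoint intervals commute. It comes with a strongly continuous projective unitary representation $U$ of $\Diff^+(S^1)$. The automorphism $\alpha_g:=\Ad U(g)$ maps $\A(I)$ onto $\A(gI)$, and is the identity on $\A(I)$ if $g$ fixes $I$ pointwise. On the M\"obius group, $U$ is a unitary representation with $U(R_t)=e^{itL_0}$ and $L_0\geq0$. Its invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic for the net. We write $\omega$ for the state of $\Omega$. We assume $H_0\neq\CC$, since otherwise our results are trivial.

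A \emph{representation} of $\A$ is a collection of normal unital $*$-homomorphisms $\pi_I:\A(I)\to B(H)$ compatible with inclusions. We usually omit the index $I$. We use the following known results.

\smallskip\noindent\textbf{(N1)} \cite{GF,GL,FJ} Each $\A(I)$ is a type III factor for which $\Omega$ is cyclic and separating. Haag duality $\A(I)'=\A(I')$ holds. The net is additive: if some intervals cover $I$, then $\A(I)$ lies in the von Neumann algebra generated by their algebras.

\smallskip\noindent\textbf{(N2)} \cite{MTW} The net is split: if $I\Subset J$, there is a type I factor between $\A(I)$ and $\A(J)$. Consequently, if $I_1$ and $I_2$ have disjoint closures, multiplication extends to an isomorphism $\A(I_1)\vt\A(I_2)\to\A(I_1)\vee\A(I_2)$.

\smallskip\noindent\textbf{(N3)} \cite{DFK,HenCol}, \cite[Sec.~2]{Gui} Consider the group of pairs $(g,u)$, where $g$ lies in the universal cover of $\Diff^+(S^1)$ and $u$ is a unitary representing $U(g)$. Every representation $\pi$ carries a unique strongly continuous unitary representation of this group in which $(g,u)$ acts by $\pi_I(u)$ whenever $g$ is the canonical lift of a diffeomorphism supported in $I$. It implements the automorphisms $\alpha_g$. Its restriction $U_\pi$ to the universal cover $G$ of the M\"obius group has positive energy \cite{Wei}.

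\smallskip
Suppose that two intervals $J_1,J_2$ cover $S^1$. For small $t$ we can write $R_t=g_1(t)g_2(t)$, with $g_i(t)$ supported in $J_i$, continuous in $t$, and trivial at $t=0$. Lift $U(g_1(t))$ continuously to unitaries $u_1(t)$ and put $u_2(t):=u_1(t)^*U(R_t)$. Then $u_i(t)\in\A(J_i)$ is strongly continuous in $t$, and (N3) gives
\begin{equation}\label{eq:fragment}
U_\pi(R_t)=\pi(u_1(t))\,\pi(u_2(t))\qquad\text{for every $\pi$ and all small $t$.}
\end{equation}

In a positive energy representation $U$ of $G$, the generator of any one-parameter group of translations is positive or negative \cite[Lem.~3.1]{Wei}. Let $L_0,L_{\pm1}$ be the usual generators and let $P_E$ be the spectral projection of $L_0$ for $(-\infty,E]$. Decomposing into lowest weight representations shows that the range of $P_E$ consists of smooth vectors and that
\begin{equation}\label{eq:sl2}
e^{itL_0}L_{\pm1}e^{-itL_0}=e^{\mp it}L_{\pm1},\qquad\|L_{\pm1}P_E\|\leq E+1.
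\end{equation}
Thus every element of the Lie algebra is bounded on the range of $P_E$, and so
\begin{equation}\label{eq:Gtame}
\|L_0U(g)P_E\|<\infty\quad\text{for all }g\in G,\qquad\lim_{g\to1}\|(U(g)-1)P_E\|=0.
\end{equation}

Finally, we recall two facts about von Neumann algebras. Any two nonzero normal unital representations of a type III factor on separable Hilbert spaces are unitarily equivalent. If $S$ is a weakly compact set of normal states and $x_n$ is a bounded sequence converging strongly to $0$, then $\sup_{\varphi\in S}\varphi(x_n^*x_n)\to0$. The second fact is part of Akemann's theorem \cite[Thm.~III.5.4]{Tak}.

\section[The C*-algebra of a conformal net]{The $\Cs$-algebra of a conformal net}\label{sec:algebra}

Let $\HH$ be the direct sum of one representation of $\A$ from each unitary equivalence class. In this section, local observables and the operators $U(g)$, $L_n$, $P_E$ act on $\HH$ unless we say otherwise. A norm estimate on $\HH$ is an estimate which is uniform over all representations.

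\subsection{Local normality at bounded energy}
For $x\in\A(I)$, the function $t\mapsto e^{itL_0}xe^{-itL_0}$ has period $2\pi$. Its Fourier modes
\[
x_m:=\frac1{2\pi}\int_0^{2\pi}e^{imt}\,e^{itL_0}xe^{-itL_0}\,dt,\qquad m\in\Z,
\]
satisfy $x_mP_E=P_{E-m}x_m$.

\begin{lemma}\label{lem:short}
For every $E\geq0$ there is a constant $C_E$ such that, for all $I$ and all $x\in\A(I)$,
\[
\|P_E(x-\omega(x))P_E\|\leq C_E\,|I|^{1/2}\,\|x\|.
\]
\end{lemma}
\begin{proof}
We may assume that $x=x^*$, that $\|x\|\leq1$ and that $|I|\leq\pi$.

We first bound the nonzero modes. Let $m\geq1$. Two rotated copies of $x$ commute unless their angles differ by at most $|I|$, so $\|[x_m,x_m^*]\|\leq|I|$. Put $n(E):=\|x_mP_E\|^2$. Then $n(E)=0$ for $E<m$, and
\[
n(E)=\|P_{E-m}x_mx_m^*P_{E-m}\|\leq n(E-m)+|I|.
\]
Hence $n(E)\leq E|I|$; this induction is taken from \cite{Buc}. As $x_{-m}=x_m^*$, we obtain
\begin{equation}\label{eq:modes}
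\|P_Ex_mP_E\|\leq(E|I|)^{1/2}\qquad\text{for }m\neq0.
\end{equation}
Since $P_Ex_mP_E=0$ for $|m|>E$, Fourier inversion gives $\|P_E(x-x_0)P_E\|\leq2E(E|I|)^{1/2}$.

It remains to compare $x_0$ with $\omega(x)$. Let $\delta_s$ be the dilations which fix the midpoint of $I$ and its antipode, parametrized so that $\tan(|\delta_sI|/4)=e^{-s}\tan(|I|/4)$. Then $|\delta_sI|\leq2e^{-s}|I|$ for $s\geq0$, and $U(\delta_s)$ has generator $aL_1+\bar aL_{-1}$ with $|a|=1/2$. Put $x^s:=\alpha_{\delta_s}(x)$. Fix a unit vector $\xi\in P_E\HH$ and set $f(s):=\langle\xi,(x^s)_0\,\xi\rangle$. The vectors $e^{-itL_0}\xi$ lie in $P_E\HH$, so \eqref{eq:sl2} allows us to differentiate under the integral defining $(x^s)_0$. We find
\[
f'(s)=i\big\langle\xi,\big(a\,[L_1,(x^s)_{-1}]+\bar a\,[L_{-1},(x^s)_{1}]\big)\xi\big\rangle.
\]
Only nonzero modes appear, and $L_{\pm1}\xi\in P_{E+1}\HH$. By \eqref{eq:sl2} and \eqref{eq:modes},
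\[
|f'(s)|\leq2(E+1)^{3/2}\,(2e^{-s}|I|)^{1/2}.
\]
In $H_0$, the vectors $x^s\Omega=U(\delta_s)x\Omega$ converge weakly to $\omega(x)\Omega$ as $s\to\infty$, by the Howe--Moore theorem. Since $\Omega$ is separating, $x^s\to\omega(x)$ in the $\sigma$-weak topology of $\A(I)$. The action on $\HH$ is normal, so $f(s)\to\omega(x)$ by dominated convergence. Integrating the bound on $f'$ gives $|f(0)-\omega(x)|\leq4(E+1)^{3/2}(2|I|)^{1/2}$, as needed.
\end{proof}

Call $a\in B(\HH)$ \emph{tame} if $\|(1-P_N)aP_E\|\to0$ as $N\to\infty$, for every $E$. Tame operators form a norm-closed algebra. It contains $U(G)$, by \eqref{eq:Gtame}.

Let $\A_c(I)$ be the norm closure of the set of $x\in\bigcup_{K\Subset I}\A(K)$ for which $g\mapsto\alpha_g(x)$ is norm continuous on $G$. This unital $\Cs$-algebra contains the averages
\[
x(h):=\int_Gh(g)\,\alpha_g(x)\,dg,
\]
where $x\in\A(K)$, $K\Subset I$, and $h$ is a continuous probability density supported close enough to $1\in G$. It is therefore strongly dense in $\A(I)$. By Fej\'er's theorem, each element of $\A_c(I)$ is a norm limit of finite linear combinations of its modes. Hence $\A_c(I)$ consists of tame operators.

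\begin{proposition}\label{prop:normal}
Let $\varphi$ be a state on $B(\HH)$, not necessarily normal, with $\varphi(P_E)=1$ for some $E$. Then $\varphi$ is normal on every $\A(I)$.
\end{proposition}
\begin{proof}
Let $\Pi$ be the GNS representation of $\varphi$, and let $\Kcal$ be the closure of the union of the ranges of the projections $\Pi(P_N)$. This space contains the GNS vector and is invariant under tame operators. By \eqref{eq:Gtame}, the operators $V(g):=\Pi(U(g))|_\Kcal$ form a strongly continuous representation of $G$. Its generator of rotations $\hat L_0$ agrees with $\Pi(L_0P_N)$ on the range of $\Pi(P_N)$. Hence $V$ has positive energy, and $f(\hat L_0)=\Pi(f(L_0))|_\Kcal$ for $f\in C_c(\R)$.

Let $\Kcal_I\subset\Kcal$ be the closed subspace of vectors whose functionals on $\A_c(I)$ extend to normal functionals on $\A(I)$. The representation of $\A_c(I)$ on $\Kcal\ominus\Kcal_I$ is disjoint from its representation on $H_0$. By construction,
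\[
V(g)\Kcal_I=\Kcal_{gI},\qquad\Kcal_J\subset\Kcal_I\quad\text{if }I\subset J.
\]

We claim that $\Kcal_I$ does not depend on $I$. Suppose that $I\subsetneq J$ share an endpoint. The translations $g_t$ fixing this endpoint can be parametrized so that $g_tJ\subset J$ for $t\geq0$ and $g_1J=I$. Then $V(g_t)\Kcal_J\subset\Kcal_J$ for $t\leq0$. If $\xi\in\Kcal_J$ and $\eta\perp\Kcal_J$, the function $t\mapsto\langle\eta,V(g_t)\xi\rangle$ thus vanishes on a half-line. The generator of $V(g_t)$ has a definite sign, so this function is the continuous boundary value of an analytic function on a half-plane. It therefore vanishes identically, and $\Kcal_I=V(g_1)\Kcal_J=\Kcal_J$. Any two intervals are joined by a finite chain of such inclusions, which proves the claim.

It follows that $\Kcal\ominus\Kcal_I$ is invariant under $V$. Suppose it is nonzero. Applying a suitable $f(\hat L_0)$, we find in it a unit vector $\eta$ in the range of some $\Pi(P_N)$. For every $I$, the state of $\eta$ on $\A_c(I)$ is disjoint from $\omega$, so the two states are at norm distance $2$. By Lemma \ref{lem:short}, their distance is at most $C_N|I|^{1/2}$. This is a contradiction when $I$ is short. Hence $\Kcal_I=\Kcal$, and the restriction of $\varphi$ to each $\A_c(J)$ extends to a normal state on $\A(J)$.

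Now let $I\Subset J$. For $h$ supported close to $1$, the map $x\mapsto x(h)$ from $\A(I)$ to $\A(J)$ is normal and takes values in $\A_c(J)$. So $x\mapsto\varphi(x(h))$ is normal on $\A(I)$. Moreover,
\[
|\varphi(x(h)-x)|\leq\|P_E(x(h)-x)P_E\|\leq2\|x\|\sup_{g\in\operatorname{supp}h}\|(U(g)^*-1)P_E\|.
\]
By \eqref{eq:Gtame}, $\varphi|_{\A(I)}$ is a norm limit of normal functionals, and hence is normal.
\end{proof}

\begin{theorem}\label{thm:uniform}
If a bounded sequence $x_n\in\A(I)$ converges strongly to $0$ on $H_0$, then $\|x_nP_E\|\to0$ on $\HH$ for every $E$.
\end{theorem}
\begin{proof}
The states $\varphi$ on $B(\HH)$ with $\varphi(P_E)=1$ form a weak$^*$ compact set. By Proposition \ref{prop:normal}, their restrictions to $\A(I)$ form a weakly compact subset $S$ of the predual. Since $\|x_nP_E\|^2=\sup_{\varphi\in S}\varphi(x_n^*x_n)$, the result follows from Akemann's theorem.
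\end{proof}

\subsection{Definition and universal property}
Let $\Afrak\subset B(\HH)$ be the $\Cs$-algebra generated by all the $\A(I)$. By \eqref{eq:fragment}, it contains $e^{itL_0}$ for every $t$.

\begin{definition}
The \emph{$\Cs$-algebra of $\A$} is the $\Cs$-subalgebra $B_\A\subset B(\HH)$ generated by the operators $af(L_0)b$, for $a,b\in\Afrak$ and $f\in C_0(\R)$.
\end{definition}

The elements of $\Afrak$ are multipliers of $B_\A$ by construction.

\begin{proposition}\label{prop:separable}
The algebra $B_\A$ is separable. If a bounded sequence $x_n\in\A(I)$ converges strongly to $0$, then $\|x_nb\|\to0$ for every $b\in B_\A$.
\end{proposition}
\begin{proof}
Let $x\in\A(I)$. By Kaplansky's density theorem and Theorem \ref{thm:uniform}, $xP_E$ is a norm limit of operators $yP_E$ with $y\in\A_c(I)$. Hence $x$ is tame, and so is every element of $\Afrak$. The operators $b$ with $\|(1-P_N)b\|\to0$ form a closed right ideal of $B(\HH)$. By tameness it contains each $af(L_0)$, so it contains $B_\A$. The second assertion now follows from Theorem \ref{thm:uniform}.

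The algebra $B_\A$ is generated by the words $x_1\cdots x_kf(L_0)y_l^*\cdots y_1^*$, where $f$ runs through a countable dense set and the letters lie in the unit balls of the algebras of intervals with rational endpoints. These balls are separable and metrizable in the strong topology. By the second assertion, a word depends norm continuously on each $x_i$ and each $y_j$. We can therefore replace the letters, one at a time, by elements of fixed countable dense sets, with arbitrarily small error.
\end{proof}

\begin{definition}\label{def:family}
Let $D$ be a $\Cs$-algebra. A \emph{family} of representations of $\A$ over $D$ is a Hilbert $D$-module $X$ with unital $*$-homomorphisms $\pi_I:\A(I)\to\Lcal(X)$ which are compatible with inclusions and \emph{continuous}. Continuity means that $\|\pi_I(x_n)\xi\|\to0$ for all $\xi\in X$ whenever $x_n$ is bounded and converges strongly to $0$. An \emph{intertwiner} of families is an adjointable map which intertwines all the $\pi_I$.
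\end{definition}

Families over $\CC$ are representations of $\A$, and base changes of families are families. By additivity and Kaplansky's theorem, equality of families and the intertwining property can be checked on the algebras of arbitrarily short intervals.

\begin{example}
Let $S$ be a compact metrizable space. A family on $H\otimes C(S)$ is the same as a collection $(\pi^s)_{s\in S}$ of representations on $H$ such that $s\mapsto\pi^s(x)\eta$ is continuous for every local observable $x$ and every $\eta\in H$. Indeed, for a unit vector $\eta$ the states $\langle\eta,\pi^s_I(\cdot)\eta\rangle$ then form a weakly compact set, and Akemann's theorem gives the continuity required in Definition \ref{def:family}.
\end{example}

\begin{theorem}\label{thm:universal}
Let $X$ be a Hilbert $D$-module. Extending to multipliers and restricting to the algebras $\A(I)$ is a bijection from nondegenerate $*$-homomorphisms $B_\A\to\Lcal(X)$ to families on $X$. It preserves spaces of intertwiners and is compatible with base change. In particular, $\Rep(B_\A)=\Rep(\A)$.
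\end{theorem}
\begin{proof}
A nondegenerate homomorphism gives a family by Proposition \ref{prop:separable}.

Conversely, let $\pi$ be a family on $X$, and choose a faithful representation of $D$ on a separable Hilbert space $H$. Then $\Lcal(X)$ acts faithfully on $X\otimes_DH$, which is a representation of $\A$ and so is equivalent to a summand of $\HH$. Restriction to this summand gives a normal homomorphism $\hat\pi:\Afrak''\to B(X\otimes_DH)$ which extends every $\pi_I$. In particular $\hat\pi(\Afrak)\subset\Lcal(X)$. By \eqref{eq:fragment}, the map $t\mapsto\hat\pi(e^{itL_0})\xi$ is norm continuous for every $\xi\in X$. If $f(\lambda)=\int k(t)e^{it\lambda}dt$ with $k\in L^1(\R)$, then $\hat\pi(f(L_0))$ is therefore the adjointable operator
\begin{equation}\label{eq:integrated}
\xi\longmapsto\int k(t)\,\hat\pi(e^{itL_0})\xi\,dt.
\end{equation}
Such $f$ are dense in $C_0(\R)$, so $\hat\pi(B_\A)\subset\Lcal(X)$. Letting $k$ run through an approximate identity shows that this action is nondegenerate. Its extension to multipliers restricts to $\pi$.

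For $b\in B_\A$, the integral $f(L_0)b=\int k(t)e^{itL_0}b\,dt$ converges in norm, by \eqref{eq:fragment} and Proposition \ref{prop:separable}. Thus every nondegenerate homomorphism inducing $\pi$ is given on $f(L_0)$ by \eqref{eq:integrated}, and so equals $\hat\pi$. The same formula shows that an intertwiner of families intertwines the actions of $B_\A$. The converse, and compatibility with base change, are immediate.
\end{proof}

We call $B_\A$, as a module over itself, the \emph{universal family}. Every family is a base change of it.

\begin{corollary}
The irreducible sectors of $\A$ form the spectrum of the separable $\Cs$-algebra $B_\A$. For every $E$, the sectors whose conformal weight $h(\pi):=\inf\operatorname{spec}L_0$ is at most $E$ form a compact subset.
\end{corollary}
\begin{proof}
The operator $b=e^{-L_0}$ lies in $B_\A$, and the subset in question is $\{\pi:\|\pi(b)\|\geq e^{-E}\}$. Sets of this form are compact, though not necessarily Hausdorff, by \cite[3.3.7]{Dix}.
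\end{proof}

\section{The continuous tensor category of a conformal net}

In this section we fuse a family over $D$ and a family over $D'$ to a family over $D\otimes D'$. We then apply the construction to the universal family. Subscripts denote tensor legs, with the factors of $H_0\otimes X\otimes Y$ numbered $0,1,2$.

\subsection{Localized families}

\begin{definition}
A \emph{trivialization} over $I$ of a family $\pi$ on $X$ is a unitary $W:H_0\otimes X_1\to X$, for some Hilbert module $X_1$, such that $\pi(x)=W(x\otimes1)W^*$ for $x\in\A(I)$.

A family $\rho$ on $H_0\otimes X$ is \emph{localized in $J$} if, for some $K\Subset J$, we have $\rho(x)=x\otimes1$ for all $x\in\A(K')$. An adjointable map $T:H_0\otimes Y\to H_0\otimes Y'$ is \emph{supported in $J$} if it commutes with $\A(K')\otimes1$ for some $K\Subset J$.
\end{definition}

Intertwiners between families localized in $J$ are supported in $J$. If $\rho$ is localized in $J$ and $x\in\A(L)$ with $L\Subset J$, then $\rho(x)$ is supported in $J$ by locality.

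\begin{lemma}\label{lem:triv}
Every family has a trivialization over every interval. Hence every family is unitarily equivalent to one localized in any given interval.
\end{lemma}
\begin{proof}
Let $I\Subset\tilde I$ and let $N$ be a type I factor between $\A(I)$ and $\A(\tilde I)$. As $\A(I)$ is a type III factor, there is an isomorphism $j:B(H_0)\to N$ which is the identity on $\A(I)$. As $\A(\tilde I)$ is a type III factor, it contains an isometry $s$ with $ss^*=j(|\Omega\rangle\langle\Omega|)$. For $\xi\in H_0$ put $v(\xi):=j(|\xi\rangle\langle\Omega|)s\in\A(\tilde I)$. Then
\[
v(\xi)^*v(\xi')=\langle\xi,\xi'\rangle,\qquad xv(\xi)=v(x\xi)\ \text{ for }x\in\A(I),\qquad\sum_nv(\xi_n)v(\xi_n)^*=1,
\]
where $(\xi_n)$ is an orthonormal basis and the sum converges strongly. Given a family $\pi$ on $X$, define $W:H_0\otimes X\to X$ by $W(\xi\otimes\eta):=\pi(v(\xi))\eta$. This map preserves inner products and intertwines the actions of $\A(I)$. It is surjective by continuity of $\pi$.
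\end{proof}

The next lemma is the form of locality which holds over maximal tensor products.

\begin{lemma}\label{lem:gap}
Suppose that $S:H_0\otimes X\to H_0\otimes X'$ is adjointable and commutes with $\A(J)\otimes1$, and that $T:H_0\otimes Y\to H_0\otimes Y'$ is supported in $J$. Then $S_{01}T_{02}=T_{02}S_{01}$.
\end{lemma}
\begin{proof}
Choose $K\Subset J$ such that $T$ commutes with $\A(K')$. By (N2) we can write $H_0=H_a\otimes H_b$ with $\A(K)\subset B(H_a)\subset\A(J)$. Then $B(H_b)\subset\A(K')$. Thus $S$ commutes with $B(H_a)$ and comes from a map $H_b\otimes X\to H_b\otimes X'$. Likewise $T$ comes from a map $H_a\otimes Y\to H_a\otimes Y'$. The two maps act on different factors of an exterior tensor product.
\end{proof}

Let $\rho$ be a family on $H_0\otimes X$, with a trivialization $W$ over $J$. For $T:H_0\otimes Y\to H_0\otimes Y'$ supported in $J$, define
\begin{equation}\label{eq:extend}
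\rho_J(T):=W_{01}T_{02}W_{01}^*:\ H_0\otimes X\otimes Y\longrightarrow H_0\otimes X\otimes Y'.
\end{equation}

\begin{lemma}\label{lem:rules}
The operator $\rho_J(T)$ does not depend on $W$, and it has the following properties.
\begin{enumerate}
\item The map $T\mapsto\rho_J(T)$ is linear, preserves products and adjoints, and does not change when $J$ is enlarged. If $L\Subset J$ and $x\in\A(L)$, then $\rho_J(x\otimes1)=\rho(x)_{01}$.
\item If $t:\rho\to\rho'$ is an intertwiner, then $t_{01}\rho_J(T)=\rho'_J(T)t_{01}$.
\item If $\rho$ is localized in an interval disjoint from $J$, then $\rho_J(T)=T_{02}$.
\item If $\rho$ is localized in $J$, then $\rho_J(T)$ is supported in $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $W'$ trivializes $\rho'$ over $J$, then $W'^*tW$ commutes with $\A(J)$. Lemma \ref{lem:gap} gives (ii), and the case $t=1$ gives independence of $W$. Part (i) is then clear, and (iii) follows by taking $W=1$.

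For (iv), choose $K\Subset J$ such that $\rho$ is trivial on $\A(K')$ and $T$ commutes with $\A(K')$. If $L\subset K'$ is short enough, there is an interval $J_1\supset J$ with $L\Subset J_1$. For $y\in\A(L)$, the operator $\rho_{J_1}(y\otimes1)=y\otimes1\otimes1$ commutes with $\rho_{J_1}(T)=\rho_J(T)$. By additivity, $\rho_J(T)$ commutes with $\A(K')$.
\end{proof}

\subsection{Fusion, braiding and balance}
Fix a \emph{base interval} $J$. Let $\rho$ and $\sigma$ be families on $H_0\otimes X$ and $H_0\otimes Y$, both localized in $J$. We use the gluing Lemma \ref{lem:glue}, which says that a family can be specified on short intervals.

\begin{proposition}\label{prop:product}
There is a unique family $\rho\circ\sigma$ on $H_0\otimes X\otimes Y$ such that
\[
(\rho\circ\sigma)(x)=\rho_{J_1}(\sigma(x))\qquad\text{whenever }J\subset J_1,\ L\Subset J_1\text{ and }x\in\A(L).
\]
It is localized in $J$. Together with the product $t\times s:=t_{01}\rho_J(s)$ of intertwiners $t:\rho\to\rho'$ and $s:\sigma\to\sigma'$, this operation is a $*$-bifunctor. It is strictly associative, has the vacuum representation as a strict unit, and is compatible with base change.
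\end{proposition}
\begin{proof}
Suppose that $|L|<|J'|/3$. If $L$ is disjoint from $J$, the formula gives $x\otimes1\otimes1$ for every choice of $J_1$. Otherwise any two choices of $J_1$ contain a third. So the formula is unambiguous, and it defines a continuous homomorphism by \eqref{eq:extend}. Any two intervals of this length fit in a common $J_1$. The homomorphisms therefore satisfy the hypotheses of Lemma \ref{lem:glue}. The formula for arbitrary $L$, and localization in $J$, follow by additivity.

By Lemma \ref{lem:rules}(i) and (ii), $t\times s$ is an intertwiner and $\times$ respects composition and adjoints. For associativity, let $J\subset J_1\Subset J_2$, and let $W$ and $W'$ trivialize $\rho$ and $\sigma$ over $J_2$. If $T$ is supported in $J_2$, then so is $\sigma_{J_2}(T)$, and
\[
\rho_{J_2}(\sigma_{J_2}(T))=W_{01}W'_{02}\,T_{03}\,W_{02}'^*W_{01}^*.
\]
Taking $T\in\A(J_1)$ shows that $W_{01}W'_{02}$ trivializes $\rho\circ\sigma$ over $J_1$. Hence $(\rho\circ\sigma)_{J_1}(T)=\rho_{J_1}(\sigma_{J_1}(T))$ for all $T$ supported in $J_1$. This gives associativity on objects and on morphisms. The assertion about the unit is clear. Finally, a base change of a trivialization is a trivialization, so \eqref{eq:extend} is compatible with base change in both variables.
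\end{proof}

Suppose that $\rho$ and $\sigma$ are localized in disjoint subintervals $I_\rho$ and $I_\sigma$ of $J$. Lemma \ref{lem:rules}(i) and (iii) give
\begin{equation}\label{eq:disjoint}
(\rho\circ\sigma)(x)=\rho(x)_{01}\ \text{ on }\A(I_\rho),\qquad(\rho\circ\sigma)(x)=\sigma(x)_{02}\ \text{ on }\A(I_\sigma).
\end{equation}
Wherever both $\rho$ and $\sigma$ act by $x\mapsto x\otimes1$, so does $\rho\circ\sigma$. These conditions determine $\rho\circ\sigma$. In this case the product therefore does not depend on the base interval, and the flip $\Sigma$ of $X$ and $Y$ is an intertwiner $\rho\circ\sigma\to\sigma\circ\rho$.

\begin{proposition}\label{prop:braid}
There are unique natural unitaries $\beta_{\rho,\sigma}:\rho\circ\sigma\to\sigma\circ\rho$ which equal $\Sigma$ whenever $\rho$ and $\sigma$ are localized in disjoint subintervals of $J$ with that of $\rho$ coming first. They satisfy the hexagon identities and are compatible with base change.
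\end{proposition}
\begin{proof}
Choose disjoint $I_-,I_+\subset J$, with $I_-$ first. By Lemma \ref{lem:triv}, there are unitary intertwiners $u$ and $v$ from $\rho$ and $\sigma$ to families localized in $I_-$ and $I_+$. We must put
\[
\beta_{\rho,\sigma}:=(v\times u)^*\,\Sigma\,(u\times v).
\]
Let $t$ be an intertwiner of families localized in $I_-$, and $s$ one of families localized in $I_+$. Lemmas \ref{lem:gap} and \ref{lem:rules}(iii) give $t\times s=t_{01}s_{02}=s_{02}t_{01}$, and so $\Sigma(t\times s)=(s\times t)\Sigma$. Hence $\beta$ is independent of $u$ and $v$, and is natural. It does not change when $I_\pm$ are shrunk. Any two ordered pairs of disjoint subintervals of $J$ are joined by a finite chain of shrinkings and enlargements, so $\beta$ is independent of $I_\pm$.

By naturality, it is enough to check the hexagons for three families localized in three successive disjoint subintervals of $J$. All the braidings involved are then flips, so the identities hold. Compatibility with base change is clear from the formula.
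\end{proof}

The unitary $e^{-2\pi iL_0}$ is central in $\Afrak$. It thus acts on every family $\rho$ by a unitary intertwiner $\theta_\rho$. This intertwiner is natural, compatible with base change, and trivial on the vacuum.

\begin{proposition}\label{prop:balance}
We have $\theta_{\rho\circ\sigma}=\beta_{\sigma,\rho}\,\beta_{\rho,\sigma}\,(\theta_\rho\times\theta_\sigma)$.
\end{proposition}
\begin{proof}
For a family $\lambda$ on $H_0\otimes X$, put
\[
c_\lambda(t):=(U(R_t)\otimes1)\,\lambda(e^{-itL_0}),\qquad\lambda^t:=\Ad c_\lambda(t)\circ\lambda,
\]
where $U(R_t)$ acts on $H_0$. If $\lambda$ is localized in $I$, then $\lambda^t$ is localized in $R_tI$. Moreover, $c_\lambda(s+t)=c_{\lambda^t}(s)c_\lambda(t)$ and $c_\lambda(2\pi)=\theta_\lambda$.

Let $K\Subset J_1\Subset J$, and apply \eqref{eq:fragment} to the cover $\{J_1,K'\}$. For small $t$ and every $\lambda$ localized in $K$, we get $c_\lambda(t)=(u_1(t)\otimes1)\lambda(u_1(t)^*)$. Lemma \ref{lem:rules}(i) then gives
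\begin{equation}\label{eq:cmult}
c_{\rho\circ\sigma}(t)=c_\rho(t)\times c_\sigma(t)
\end{equation}
for $\rho,\sigma$ localized in $K$. In particular $(\rho\circ\sigma)^t=\rho^t\circ\sigma^t$. By the cocycle identity, \eqref{eq:cmult} continues to hold as $t$ increases, for as long as $\rho^t$ and $\sigma^t$ remain localized in $K$.

Enlarging $J$ changes none of our operations. We may therefore assume that there are three short intervals $I_1$, $I_2=R_{2\pi/3}I_1$ and $I_3=R_{4\pi/3}I_1$, compactly contained in $J$ in this order. By naturality, we may assume that $\rho=\rho_1$ is localized in $I_1$ and $\sigma=\sigma_2$ in $I_2$. Rotating by multiples of $2\pi/3$ gives families $\rho_i,\sigma_i$ localized in $I_i$, for $i\in\Z/3$, and unitaries
\[
a_i:=c_{\rho_i}(2\pi/3):\rho_i\to\rho_{i+1},\qquad b_i:=c_{\sigma_i}(2\pi/3):\sigma_i\to\sigma_{i+1}.
\]
They satisfy $\theta_\rho=a_3a_2a_1$ and $\theta_\sigma=b_1b_3b_2$.

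The family $\rho_i\circ\sigma_{i+1}$ does not depend on the base interval. We can thus apply \eqref{eq:cmult} to it, using the rotated base interval which contains $I_i,I_{i+1},I_{i+2}$ in this order. The operator $b_{i+1}$ is supported in a subinterval disjoint from $I_i$, so Lemma \ref{lem:rules}(iii) gives $c_{\rho_i\circ\sigma_{i+1}}(2\pi/3)=(a_i)_{01}(b_{i+1})_{02}$. Therefore
\begin{align*}
\theta_{\rho\circ\sigma}&=(a_3)_{01}(b_1)_{02}\,(a_2)_{01}(b_3)_{02}\,(a_1)_{01}(b_2)_{02}\\
&=(a_3\times1)\,\beta_{\sigma_2,\rho_3}\,(b_1\times a_2)\,(b_3\times1)\,\beta_{\rho_2,\sigma_3}\,(a_1\times b_2).
\end{align*}
In the second line all operations refer to $J$. We have used that both braidings are flips, and that $a_2$ and $b_2$ are supported in a subinterval of $J$ disjoint from $I_1$. By naturality of $\beta$, this line equals $\beta_{\sigma,\rho}\beta_{\rho,\sigma}(a_3a_2a_1\times b_1b_3b_2)$.
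\end{proof}

\subsection{Proof of the conjecture}
A localized family over $\CC$ with $X=\CC$ is a localized \emph{endomorphism} in the sense of Doplicher, Haag and Roberts. Since the local algebras are type III factors, every nonzero representation is equivalent to an endomorphism localized in any given interval. On endomorphisms, the operations $\circ$, $\times$ and $\beta$ are the usual tensor product and braiding of $\Rep(\A)$. These agree with Connes fusion by \cite[Sec.~6]{Gui}. Other conventions in the literature differ by reversing the tensor product or the braiding, which does not affect the following statement.

\begin{theorem}\label{thm:main}
For every conformal net $\A$, the algebra $B_\A$ is a balanced continuous tensor category, with unit $H_0$ and balance $e^{-2\pi iL_0}$. Its underlying balanced $\Ws$-tensor category is $\Rep(\A)$.
\end{theorem}
\begin{proof}
Write $B=B_\A$. It is separable by Proposition \ref{prop:separable}, and we identify its correspondences with families by Theorem \ref{thm:universal}. Lemma \ref{lem:triv} gives a family $\uu$ on $H_0\otimes B$, localized in $J$, and a unitary intertwiner $V$ from $\uu$ to the universal family. For any family $X$, base change gives a localized family $\uu_X:=\uu\otimes_BX$ and a unitary intertwiner $V_X:\uu_X\to X$, natural in $X$.

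Define $\Tcal:=\uu\circ\uu$. This is a family over $B\otimes B$, and hence a $B$--$(B\otimes B)$-correspondence. By Proposition \ref{prop:product},
\[
X\boxtimes Y=\Tcal\otimes_{B\otimes B}(X\otimes Y)=\uu_X\circ\uu_Y.
\]
We take as associator the composite
\[
(X\boxtimes Y)\boxtimes Z\xrightarrow{\ V_{X\boxtimes Y}\times1\ }\uu_X\circ\uu_Y\circ\uu_Z\xrightarrow{\ (1\times V_{Y\boxtimes Z})^*\ }X\boxtimes(Y\boxtimes Z).
\]
The unitors are $V_X(V_{H_0}\times1)$ and $V_X(1\times V_{H_0})$, the braiding is $\beta_{\uu_X,\uu_Y}$, and the balance is $\theta_X$. All these unitaries are natural and compatible with base change. As explained in Section \ref{sec:ctc}, they are therefore induced by intertwiners of correspondences.

The maps $V$ identify every bracketing of a product $X_1\boxtimes\cdots\boxtimes X_n$ with the strict product $\uu_{X_1}\circ\cdots\circ\uu_{X_n}$, and under these identifications the associators become identities. The pentagon and triangle identities thus follow from Proposition \ref{prop:product}, the hexagons from Proposition \ref{prop:braid}, and \eqref{eq:balance} from Proposition \ref{prop:balance}. Over $\CC$, the functor $X\mapsto\uu_X$ with tensorator $V_{X\boxtimes Y}$ is a balanced tensor equivalence from $\Rep(B)$ to the category of representations localized in $J$. This identifies the underlying category with $\Rep(\A)$.
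\end{proof}

\section{The Drinfeld centre}

We now work over $\CC$, with representations localized in the base interval $J$. An object of the unitary Drinfeld centre $\Zcal(\Rep(\A))$ is a representation $\rho$ with a \emph{half-braiding}. This means natural unitaries $e_\sigma:\rho\circ\sigma\to\sigma\circ\rho$ such that $e_{\lambda\circ\sigma}=(1\times e_\sigma)(e_\lambda\times1)$. Morphisms are intertwiners compatible with the half-braidings. For any $K\subset J$, it is equivalent to give $e$ only on the endomorphisms localized in $K$. We write $\F(I):=\A(I)\vt\A(I)$.

\subsection{Flip endomorphisms}
The following construction is a local form of one in \cite{LX}. Let $q:S^1\to S^1$ be a smooth orientation-preserving double covering. A section $\phi$ of $q$ over an interval $I$ extends to a diffeomorphism of $S^1$. It thus gives an isomorphism $\alpha_\phi:\A(I)\to\A(\phi I)$, which does not depend on the extension.

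\begin{lemma}\label{lem:flip}
Let $K_0\Subset J_0$, and let $\phi_1,\phi_2$ be the sections of $q$ over $J_0$. There is a unitary $Z:H_0\to H_0\otimes H_0$ such that
\[
\tau(x\otimes y):=Z\alpha_{\phi_1}(x)\alpha_{\phi_2}(y)Z^*
\]
defines a normal injective unital endomorphism of $\F(J_0)$ with the following properties.
\begin{enumerate}
\item It is the identity on the component of $J_0\setminus\overline{K_0}$ before $K_0$, and the flip on the component after $K_0$.
\item If $K_0\subset M\subset J_0$, then $Z^*\F(M')Z$ is generated by the algebras of the two components of $q^{-1}(M')$, and $\tau(\F(M))\subset\F(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_1,\psi_2$ be the sections over $K_0'$, numbered so that $\psi_i=\phi_i$ on the component before $K_0$. Then $\psi_i=\phi_{3-i}$ on the component after $K_0$. By (N2), the $\phi_i$ define a normal faithful representation of $\F(J_0)$ on $H_0$, and the $\psi_i$ define one of $\F(K_0')$. The latter algebra is a type III factor, so there is a unitary $Z$ with $Z\alpha_{\psi_1}(x)\alpha_{\psi_2}(y)Z^*=x\otimes y$ for $x,y\in\A(K_0')$. This gives (i) and the first part of (ii). The preimages of $M$ and $M'$ are disjoint, so $\tau(\F(M))\subset\F(M')'=\F(M)$.
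\end{proof}

We call $\tau$ a \emph{flip endomorphism with core $K_0$}. On a tensor power of $\A(J_0)$, we write $\tau_{ij}$ for $\tau$ acting on legs $i$ and $j$. In this section $x_i$ denotes $x$ placed in leg $i$.

Let $K\Subset J_0$, and let $\kappa$ be a composite of maps $\tau_{ij}$ built from flip endomorphisms whose cores lie in some $K_1\Subset K$. After $K_1$, the map $\kappa$ acts as a permutation of the legs. We will use the following fact.
\begin{equation}\label{eq:kappa}
\parbox{0.85\linewidth}{If this permutation fixes the first leg, then $x\mapsto\kappa(x_1)$ extends from $\A(J_0)$ to a representation of $\A$ localized in $K$.}
\end{equation}
Indeed, we let $\A(K_1')$ act by $x\mapsto x_1$, which is consistent by (i). Two short intervals either both lie in $J_0$, or both lie in $K_1'$, or one lies in $K$ and the other in $K'$. In the last case their images commute by (ii). So Lemma \ref{lem:glue} applies.

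\begin{proposition}\label{prop:fixed}
Let $K\Subset M$, and let $M_1$ and $M_2$ be the components of $M\setminus\overline K$ before and after $K$. If $y\in\A(M)$ is fixed by every endomorphism localized in $K$, then $y\in\A(M_1)\vee\A(M_2)$.
\end{proposition}
\begin{proof}
Inner endomorphisms show that $y$ commutes with $\A(K)$. Any nonzero representation $\lambda$ on $H_0\otimes X$ localized in $K$ is conjugate to an endomorphism localized in $K$, by a unitary whose matrix entries lie in $\A(K)$. Hence $\lambda(y)=y\otimes1$.

Choose $J_0\Supset M$, and flip endomorphisms $\tau,\tau'$ of $\F(J_0)$ with cores compactly contained in $K$. Put $z:=\tau(y\otimes1)\in\F(M)$. By \eqref{eq:kappa}, the element $y_1$ of the third tensor power is fixed by each of
\[
\tau_{12}\tau_{12},\qquad\tau_{12}\tau'_{13}\tau_{12},\qquad\tau_{13}\tau_{13},\qquad\tau_{13}\tau'_{23}\tau_{12}.
\]
Compare the first two maps, and then the last two. Since $\tau_{12}$ and $\tau_{13}$ are injective, we obtain
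\[
\tau'_{13}(z_{12})=z_{12},\qquad\tau'_{23}(z_{12})=z_{13}.
\]
Let $x$ be localized in $J_0$ after the core of $\tau'$. Then $[x_1,z_{12}]=\tau'_{13}([x_3,z_{12}])=0$. If instead $x$ is localized before that core, then $\tau'_{23}([x_2,z_{12}])=[x_2,z_{13}]=0$, so $[x_2,z_{12}]=0$.

The core of $\tau'$ can be placed anywhere in $K$, and $z$ also commutes with $\F(M')$. By additivity, $z$ commutes with $\A(M_1')\vt\A(M_2')$, so $z\in\A(M_1)\vt\A(M_2)$. On this algebra, $\tau(a\otimes b)=ab\otimes1$. Since $y\otimes1=\tau(z)$, the claim follows.
\end{proof}

\subsection{Classification of half-braidings}
We first show that a half-braiding can be made trivial on the endomorphisms localized in a given interval.

\begin{proposition}\label{prop:coboundary}
Let $K\Subset M\subset J$. Let $\rho$ be an endomorphism localized in a component of $M\setminus\overline K$, with a half-braiding $e$. There is a unitary $w\in\A(M)$ such that $e_\sigma=\sigma(w)^*w$ for all endomorphisms $\sigma$ localized in $K$.
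\end{proposition}
\begin{proof}
Choose $J_0$ with $K\Subset J_0\Subset M$ such that $\rho$ is localized in $J_0$. For $\sigma$ as in the statement, $\rho\circ\sigma=\sigma\circ\rho$ and $e_\sigma\in\A(J_0)$. By precomposing $z\mapsto z^2$ with a diffeomorphism, we obtain a double covering $q$ for which $\phi_1$ is the inclusion of $J_0$ and $L:=\phi_2(K)$ contains $\overline{M'}$. Then $L$ is disjoint from $J_0$, and $K\Subset L'\Subset M$. Let $N$ be generated by the algebras of the two components of $L'\setminus\overline K=q^{-1}(K')$.

A \emph{transporter} will mean a unitary intertwiner $t:\sigma\to\sigma'$ between endomorphisms localized in $K$ and in $L$ respectively. We claim that transporters generate $N'$. They clearly commute with $N$. Conversely, suppose $y$ commutes with all of them. Taking $\sigma=\id$ and $\sigma'$ inner shows that $y\in\A(L')$. Then $\sigma(y)=t^*\sigma'(y)t=y$ for every $\sigma$, so $y\in N$ by Proposition \ref{prop:fixed}. This proves the claim.

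Take $\tau$ and $Z$ from Lemma \ref{lem:flip}, with core $K_0\Subset K$. Then $ZN'Z^*=\F(K)$. The map
\[
\Psi:=\tau\circ\Ad Z
\]
is a normal injective homomorphism on $Z^*\F(J_0)Z$. This algebra contains $N'$ and $\A(J_0)$. For $x\in\A(J_0)$ we have $\Psi(x)=\tau^2(x\otimes1)$, so by \eqref{eq:kappa} the restriction of $\Psi$ to $\A(J_0)$ extends to a representation $\lambda$ localized in $K$.

Let $t:\sigma\to\sigma'$ be a transporter. For $x\in\A(J_0)$ we have $t\sigma(x)=xt$, and hence $\Psi(t)\lambda(\sigma(x))=\lambda(x)\Psi(t)$. Also $\Psi(t)\in\F(K)$ commutes with $\A(K')\otimes1$. Since $J_0$ and $K'$ cover the circle, $\Psi(t)$ is an intertwiner $\lambda\circ\sigma\to\lambda$. By Lemma \ref{lem:rules}(iii), $1_\rho\times\Psi(t)=\Psi(t)$. Naturality and multiplicativity of $e$ now give
\[
e_\lambda\Psi(t)=\Psi(t)\,e_{\lambda\circ\sigma}=\Psi(t)\,\lambda(e_\sigma)\,e_\lambda=\Psi(te_\sigma)\,e_\lambda.
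\]
As transporters generate $N'$, it follows that $\Ad e_\lambda$ maps $\Psi(N')$ into the image of $\Psi$. Thus $\Psi^{-1}\circ\Ad e_\lambda\circ\Psi$ is a normal unital representation of $N'$ on $H_0$, which sends each transporter $t$ to $te_\sigma$. The algebra $N'\cong\F(K)$ is a type III factor. Hence there is a unitary $w$ on $H_0$ with
\[
w^*tw=te_\sigma\qquad\text{for every transporter }t:\sigma\to\sigma'.
\]
Taking $\sigma=\id$ and $\sigma'$ inner shows that $w\in\A(L')\subset\A(M)$. For general $t$ we then have $w^*t=\sigma'(w^*)t=t\sigma(w^*)$, and so $e_\sigma=\sigma(w)^*w$.
\end{proof}

\begin{theorem}\label{thm:centre}
Let $\A$ be a conformal net. The functor $\Tcal\otimes_{B_\A\otimes B_\A}-$ lifts to an equivalence of $\Ws$-tensor categories
\[
\Phi:\Rep(\A\otimes\A)=\Rep(B_\A\otimes B_\A)\longrightarrow\Zcal(\Rep(\A)).
\]
It sends $\rho_1\otimes\rho_2$ to $\rho_1\circ\rho_2$ with the half-braiding $(\beta_{\rho_1,\sigma}\times1)(1\times\beta_{\sigma,\rho_2}^{-1})$.
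\end{theorem}
\begin{proof}
For two subintervals of $J$ with disjoint closures, their \emph{gap} is the subinterval of $J$ between them, and their \emph{hull} is the smallest subinterval of $J$ containing both. Fix two such intervals $I_1,I_2\Subset J$, with $I_1$ first, and let $K$ be their gap.

\emph{Localized pairs.} By Theorem \ref{thm:universal}, a representation of $B_\A\otimes B_\A$ is a commuting pair $\mu=(\mu^1,\mu^2)$ of representations of $\A$. Call the pair localized if it acts on a space $H_0\otimes H_0\otimes X$ and there are intervals $K_i\Subset I_i$ such that
\[
\mu^1(x)\mu^2(y)=x\otimes y\otimes1\qquad\text{for }x\in\A(K_1'),\ y\in\A(K_2').
\]
For an arbitrary pair on $H$, the unitary constructed in Lemma \ref{lem:triv} for $\mu^1$ intertwines $1\otimes\mu^2$ with $\mu^2$. Applying that lemma twice gives an equivalent localized pair with $X=H$. The same argument works with any intervals in place of the $K_i'$, so commuting pairs are exactly the representations of the net $\A\otimes\A$. Since $\A(K_1')\vt\A(K_2')$ is a type III factor, every nonzero pair is also equivalent to a localized pair with $X=\CC$. Such pairs are localized endomorphisms of $\A\otimes\A$, and their tensor product is composition.

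\emph{The functor.} For a localized pair and intervals $K_i\subset M_i\subset I_i$, Haag duality gives
\begin{equation}\label{eq:pair}
\mu^i(\A(M_i))\subset\A(M_1)\vt\A(M_2)\vt B(X).
\end{equation}
Let $\iota:\A(I_1)\vt\A(I_2)\to\A(I_1)\vee\A(I_2)$ be the multiplication isomorphism. Define $\Phi(\mu)$ on $H_0\otimes X$ to be $(\iota\otimes\id)\circ\mu^i$ on $\A(I_i)$, and $x\mapsto x\otimes1$ on intervals disjoint from $K_1\cup K_2$. Take $K_i\Subset M_i\Subset I_i$. Two short intervals either both lie in $I_1\cup I_2$, or both miss $K_1\cup K_2$, or one lies in $M_1\cup M_2$ and the other misses it. By \eqref{eq:pair} and Lemma \ref{lem:glue}, $\Phi(\mu)$ is a representation. An intertwiner $t$ of localized pairs has matrix entries in $\A(K_1)\vt\A(K_2)$, for $K_i$ chosen to serve both pairs. We put $\Phi(t):=(\iota\otimes\id)(t)$.

In the localized pair with $X=H$ found above, $\mu^i$ acts only on $H$ and the $i$-th copy of $H_0$. There it is the base change of a copy $\uu_i$ of the universal family localized in $I_i$. By \eqref{eq:disjoint}, $\Phi(\mu)=(\uu_1\circ\uu_2)\otimes_{B_\A\otimes B_\A}H$. So $\Phi$ is naturally isomorphic to $\Tcal\otimes_{B_\A\otimes B_\A}-$.

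From now on we take $X=\CC$, and write $\tilde K$ and $\tilde J$ for the gap and the hull of $K_1$ and $K_2$. We have $\Phi(\mu\circ\nu)=\Phi(\mu)\circ\Phi(\nu)$. We also have $\Phi(\mu)\circ\sigma=\sigma\circ\Phi(\mu)$ for every endomorphism $\sigma$ localized in $K$. Both equalities are immediate on the algebras of the intervals $I_1,I_2,\tilde K,\tilde J'$, which cover the circle. Intertwiners between such $\sigma$ lie in $\A(K)$, where $\Phi(\mu)$ is the identity. So $e_\sigma:=1$ defines a half-braiding on $\Phi(\mu)$.

An intertwiner $y:\Phi(\mu)\to\Phi(\nu)$ is a morphism in the centre exactly when $\sigma(y)=y$ for all $\sigma$ localized in $K$. This holds for $y=\iota(t)$. Thus $\Phi$ is a faithful strict tensor functor to the centre. The formula for $\rho_1\otimes\rho_2$ holds because both braidings in it are trivial when $\rho_i$ is localized in $I_i$ and $\sigma$ in $K$.

\emph{Fullness.} Let $y:\Phi(\mu)\to\Phi(\nu)$ be a morphism in the centre. It lies in $\A(\tilde J)$ and commutes with $\A(\tilde K)$. Every endomorphism localized in $\tilde K$ is conjugate to one localized in $K$ by a unitary of $\A(\tilde K)$, and therefore fixes $y$. By Proposition \ref{prop:fixed}, $y\in\A(K_1)\vee\A(K_2)$. Then $\iota^{-1}(y)$ intertwines $\mu^i$ and $\nu^i$ on both $\A(I_i)$ and $\A(K_i')$. It is thus an intertwiner of pairs.

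\emph{Essential surjectivity.} Let $(\rho,e)$ be a nonzero object of the centre. Choose any $K_i\Subset I_i$. We may assume that $\rho$ is an endomorphism localized in $K_1$. Apply Proposition \ref{prop:coboundary} to $\tilde K\Subset\tilde J$, and put $\Theta:=\Ad w\circ\rho$. On an endomorphism $\sigma$ localized in $\tilde K$, the half-braiding transported to $\Theta$ is $\sigma(w)e_\sigma w^*=1$. In particular $\Theta$ commutes with every such $\sigma$. Naturality for inner endomorphisms shows that $\Theta$ is the identity on $\A(\tilde K)$. It is also the identity on $\A(\tilde J')$, because $w\in\A(\tilde J)$.

Let $K_i\subset M_i\subset I_i$ and $x\in\A(M_i)$. Then $\Theta(x)$ lies in the algebra of the hull of $M_1$ and $M_2$. For $\sigma$ localized in their gap, $\sigma(\Theta(x))=\Theta(\sigma(x))=\Theta(x)$. Proposition \ref{prop:fixed} gives
\[
\Theta(\A(M_i))\subset\A(M_1)\vee\A(M_2).
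\]
Define $\mu^i$ to be $\iota^{-1}\circ\Theta$ on $\A(I_i)$, and $x\mapsto x_i$ on $\A(K_i')$. These definitions agree on the overlap, which lies in $\tilde K\cup\tilde J'$, and they satisfy \eqref{eq:pair}. Take $K_i\Subset M_i\Subset I_i$. On a short interval not contained in $I_i$, the image of $\mu^i$ lies in the $i$-th copy of $\A(M_i')$. On a short interval not contained in $K_j'$, the image of $\mu^j$ lies in $\A(M_1)\vt\A(M_2)$. These algebras commute. It follows that Lemma \ref{lem:glue} applies to each $\mu^i$, and that the two resulting representations commute. They form a localized pair with $\Phi(\mu)=\Theta$, and the two half-braidings agree on endomorphisms localized in $K$. Hence $(\rho,e)\cong\Phi(\mu)$.
\end{proof}

\appendix
\section{Technical proofs}

This appendix contains the gluing lemma used in Sections 4 and 5. For representations on Hilbert spaces, statements of this kind are well known; compare \cite[Sec.~1]{BDH}. We give a proof for families which does not use strong additivity.

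\begin{lemma}\label{lem:glue}
Let $X$ be a Hilbert module and $\delta>0$. Suppose that we are given continuous unital $*$-homomorphisms $\pi:\A(I)\to\Lcal(X)$ for all intervals with $|I|<\delta$. Assume that they are compatible with inclusions, and that their images commute for intervals with disjoint closures. Then they extend uniquely to a family.
\end{lemma}
\begin{proof}
Let $I$ be any interval, and choose a diffeomorphism $g$ with $|gI|<\delta$. Write $g=g_n\cdots g_1$, with each $g_k$ supported in an interval $I_k$ of length less than $\delta/3$; see the appendix of \cite{DFK}. Choose unitaries $u_k\in\A(I_k)$ representing $U(g_k)$, and put
\[
u:=\pi(u_n)\cdots\pi(u_1),\qquad\pi_I(x):=u^*\pi(\alpha_g(x))u\quad\text{for }x\in\A(I).
\]
This is a continuous unital homomorphism.

If $y\in\A(L)$ with $|L|<\delta/3$, then $\pi(u_k)\pi(y)\pi(u_k)^*=\pi(\alpha_{g_k}(y))$. Indeed, either $L$ and $I_k$ have disjoint closures, in which case both sides equal $\pi(y)$, or they lie in a common interval of length less than $\delta$. Now let $L\subset I$ be so short that $L$ and all the intervals $g_k\cdots g_1L$ have length less than $\delta/3$. Applying this identity $n$ times shows that $\pi_I=\pi$ on $\A(L)$.

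By additivity and Kaplansky's theorem, a continuous homomorphism on $\A(I)$ is determined by its restrictions to all sufficiently short subintervals. Hence the $\pi_I$ are independent of the choices, are compatible with inclusions, and form the unique extension of $\pi$.
\end{proof}

\end{document}
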